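\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage[onehalfspacing]{setspace}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Id}{\mathbb{I}}

\begin{document}

\title{A Dutch-book certificate for common priors and stoquastic Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the complexity of verifying that many agents, each with beliefs about a few coordinates of a large state, share an approximate common prior. This is also the problem of verifying that a stoquastic local Hamiltonian is nearly frustration-free. With an inverse-polynomial gap, the frustration-free problem is MA-complete. Aharonov and Grilo (2019) placed it in NP when the gap is constant, the degree is bounded and the local ground states are uniform, and left the non-uniform case open. We prove that the constant-gap problem is in NP for all stoquastic local Hamiltonians, with arbitrary amplitudes, weights and degrees, even when a small constant frustration is tolerated. Hence, the frustration-free stoquastic PCP conjecture is equivalent to MA${}={}$NP without any of these restrictions. The core of the certificate is one state from which a sequence of subjectively fair bets yields almost no expected profit.
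\end{abstract}

\newpage

\section{Introduction}

Agents with different information have a common prior when their beliefs are the conditionals of one distribution. If a state is a list of $n$ variables, and each agent is concerned with only a few of them, the beliefs have a short description, but the prior may have exponentially many entries. Can a short proof convince a deterministic verifier that a common prior exists, at least approximately? We show that it can.

The same question has been studied in quantum complexity theory. A local Hamiltonian is \emph{stoquastic} when its terms have nonpositive off-diagonal entries, and \emph{frustration-free} when one vector minimizes all terms at once. Each stoquastic term encodes the beliefs of an agent, and the Hamiltonian is frustration-free exactly when these agents have a common prior. Distinguishing zero from inverse-polynomial frustration is complete for MA, the randomized version of NP (Bravyi et al.\ 2006, Bravyi and Terhal 2009). The stoquastic PCP conjecture says that the problem remains MA-hard when the gap is a constant.

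Aharonov and Grilo (2019) proved that the constant-gap problem is in NP under three restrictions. The Hamiltonian is \emph{uniform}, meaning that every belief is a uniform distribution on its support. Each variable appears in a bounded number of terms. Finally, the frustration of the positive instances is zero or negligible. Their verifier looks for a short path from a given state to a state that some agent rules out. Without uniformity, agents can be far from a common prior although nobody rules out anything, and they left this case open.

We remove all three restrictions. For every locality, alphabet size and $\varepsilon>0$, there is a constant $\eta>0$ such that distinguishing frustration at most $\eta$ from frustration at least $\varepsilon$ is in NP (Theorem \ref{Thm:NP}). The proof has two parts.

First, we establish a Dutch-book theorem. A bookmaker repeatedly picks an agent, bets that the current state will surprise him more than he expects, and lets him redraw the state from his belief. Each bet is fair for the agent. We show that the incoherence of the agents is at most the expected profit of the bookmaker plus the growth of entropy. Entropy cannot exceed a multiple of $n$, so incoherent agents lose in expectation within $O(n)$ rounds, whatever the initial state. Thus, one initial state at which the profit is small certifies an approximate common prior. When no variable is much more popular than the average, each bet typically depends on a bounded number of earlier rounds, and the profit can be estimated deterministically.

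Second, we reduce the general case to this balanced case. We sort the variables into bands by their popularity, and show that distant bands can be made independent at almost no cost. A term that involves several bands, and is nearly satisfied, can then be replaced by one agent for each band.

Two limits should be noted. We do not decide the stoquastic PCP conjecture: we show that its frustration-free version is equivalent to MA${}={}$NP. Moreover, $\eta$ is obtained by compactness, and we do not cover arbitrary pairs of thresholds $\eta<\varepsilon$.

\paragraph{Related literature}

Morris (1994) and Samet (1998) characterize common priors by the absence of agreeable bets, and Rodrigues-Neto (2009) by equations along cycles of states. In our setting these bets and cycles can be exponentially large. Emerson (2026) studies the complexity of the compatibility of succinctly encoded conditional distributions. We assume instead that beliefs are local, and allow for a gap.

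The closest papers are Bravyi and Terhal (2009) and Aharonov and Grilo (2019). From the first, we take the structure of stoquastic ground spaces (Lemma \ref{Lem:kernel}) and the idea of following a random walk while recording ratios of amplitudes. From the second, we take the idea that a constant gap forces a growth that the state space cannot sustain, and that this can be seen in bounded light cones. They measure the growth of a support. We use the entropy balance of a Markov chain, which is familiar in nonequilibrium statistical mechanics (Schnakenberg 1976, Lebowitz and Spohn 1999). The counting of backward dependencies in Lemma \ref{Lem:cone} is standard; see, e.g., Nguyen and Onak (2008). Lemma \ref{Lem:bands} adapts the conditioning technique of Barak et al.\ (2011) and Raghavendra and Tan (2012), in the quantum form of Brand\~{a}o and Harrow (2016).

\section{Framework}

There are $n$ \emph{sites} and an alphabet $\Sigma$ with $q\geq2$ letters. A \emph{state} is an element of $\Omega=\Sigma^n$. There are $m$ agents. Agent $i$ has a weight $w_i>0$, with $\sum_iw_i=1$, and a nonempty \emph{support} $S_i$ of at most $k$ sites. The \emph{degree} of site $v$ is $d_v=\sum_{i:v\in S_i}w_i$. We discard the sites of degree zero and let $\Delta=\max_vd_v$. Note that $\sum_vd_v\leq k$.

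We write $h$ for Shannon entropy, $I(\cdot\,;\cdot)$ for mutual information and $\KL$ for relative entropy, all in nats. We write $\TV$ for total variation distance and $\Id$ for the identity matrix.

\begin{definition}
A \textbf{belief rule} on a set of sites $S$ is a family of disjoint nonempty subsets of $\Sigma^S$, called \textbf{cells}, with a strictly positive probability distribution $p_C$ on each cell $C$. The elements of $\Sigma^S$ in no cell are \textbf{ruled out}. A \textbf{belief system} assigns to each agent $i$ a belief rule on $S_i$.
\end{definition}

Agent $i$ observes the sites outside $S_i$ and the cell. So, his \emph{information sets} are the sets $A=C\times\{y\}$, where $C$ is a cell and $y$ lists the letters outside $S_i$. His belief $p_A$ on $A$ is the copy of $p_C$. Let $O_i\subseteq\Omega$ be the set of states in none of his information sets. Given a distribution $\pi$ on $\Omega$, let $\pi_A$ be its conditional on $A$.

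\begin{definition}
The \textbf{incoherence} of agent $i$ with $\pi$ is
\begin{equation}
e_i(\pi)=\pi(O_i)+\sum_{A}\pi(A)\left(1-c_A^2\right),\qquad c_A=\sum_{x\in A}\sqrt{\pi_A(x)p_A(x)}, \label{Eq:incoherence}
\end{equation}
where $A$ ranges over his information sets of positive probability. Let $e(\pi)=\sum_iw_ie_i(\pi)$. The incoherence of the belief system is $\lambda=\min_\pi e(\pi)$.
\end{definition}

We have $e(\pi)=0$ if and only if $\pi$ is a \emph{common prior}: it gives probability zero to each $O_i$, and its conditionals are the beliefs of the agents wherever they are defined.

The next example will accompany the analysis.

\begin{example}
There are $n$ coins and $2n$ agents with equal weights. Each coin has two appraisers, who see all the other coins. One gives probability $9/10$ to heads, the other $3/4$. There is no common prior, yet no state is ruled out.\hfill$\triangle$
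\end{example}

\section{Belief systems and Hamiltonians}

A real symmetric matrix is \emph{stoquastic} if its off-diagonal entries are nonpositive. We identify a matrix indexed by $\Sigma^S$ with its tensor product with the identity on the other sites, and write $\preceq$ for the positive semidefinite order.

\begin{definition}
A \textbf{stoquastic $k$-local Hamiltonian} is a matrix $H=\sum_iw_iH_i$, where each term $H_i$ is a stoquastic matrix indexed by $\Sigma^{S_i}$, with $0\preceq H_i\preceq\Id$. Its \textbf{frustration} $\lambda(H)$ is its least eigenvalue.
\end{definition}

Replacing the entries of a vector by their absolute values does not increase its energy $\langle\psi,H\psi\rangle$. Hence, $\lambda(H)$ is attained at $\psi=\sqrt{\pi}$ for some distribution $\pi$.

The \emph{projector} of a belief rule is $\Pi=\sum_C\sqrt{p_C}\sqrt{p_C}^{\,T}$. It is an orthogonal projector with nonnegative entries, so $\Id-\Pi$ is stoquastic. By (\ref{Eq:incoherence}),
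\[
e_i(\pi)=\langle\sqrt\pi,(\Id-\Pi_i)\sqrt\pi\rangle .
\]
Therefore, the incoherence of a belief system is the frustration of $\sum_iw_i(\Id-\Pi_i)$. Conversely, every stoquastic term defines a belief rule.

\begin{lemma}[Bravyi and Terhal, 2009]\label{Lem:kernel}
The orthogonal projector onto the kernel of a positive semidefinite stoquastic matrix is the projector of a belief rule.
\end{lemma}

\textbf{Proof.} Split the matrix into irreducible blocks. By the Perron--Frobenius theorem, the least eigenvalue of each block is simple and has a strictly positive eigenvector. So, the kernel is spanned by nonnegative unit vectors with disjoint supports. Their squares are the distributions $p_C$.\hfill$\blacksquare$

\bigskip

Thus, $\lambda(H)=0$ if and only if the belief rules given by the kernels of the terms have a common prior.

\begin{example}
For each coin, the two appraisers have projectors of rank one, onto unit vectors with inner product $c=(3\sqrt3+1)/\sqrt{40}$. The average of the two has largest eigenvalue $(1+c)/2$. So, $\lambda=(1-c)/2\approx0.010$ for every $n$.\hfill$\triangle$
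\end{example}

\section{The Dutch-book theorem}

The bookmaker offers agent $i$ the bet that pays her
\[
g_i(x)=
\begin{cases}
-\ln p_A(x)-h(p_A) & \text{if $x$ is in the information set $A$,}\\
1 & \text{if } x\in O_i .
\end{cases}
\]
This bet depends only on the sites in $S_i$, and it has expectation zero under each $p_A$. Let $T_i$ be the Markov kernel that redraws $x\in A$ from $p_A$ and leaves $x\in O_i$ unchanged. Kernels act on distributions from the right and on functions from the left.

In each round, the bookmaker draws an agent $i$ from $w$, settles $g_i$ at the current state, and moves the state with $T_i$. With $T=\sum_iw_iT_i$, her expected profit per round over $N$ rounds, starting from $x$, is
\[
G_N(x)=\frac1N\sum_{s=0}^{N-1}\sum_iw_i\,(T^sg_i)(x).
\]
The bets form a \emph{Dutch book} if $G_N(x)>0$ for all $x$. Fix $B\geq1$ such that all probabilities in all cells are at least $e^{-B}$. Then $|g_i|\leq B$.

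\begin{theorem}\label{Thm:DB}
For every belief system and every $N\geq1$:
\begin{enumerate}
\item for every state $x$, \quad $\lambda\leq G_N(x)+\dfrac{n\ln q}{N}$;
\item for every distribution $\pi$, \quad $\E_\pi G_N\leq3B\exp(k\Delta N)\sqrt{e(\pi)}$.
\end{enumerate}
In particular, a common prior exists if and only if there is no $N$ for which the bets form a Dutch book.
\end{theorem}

Call a belief system \emph{$D$-balanced} if $n\Delta\leq D$. For such systems, and $N$ proportional to $n$, the constants in both parts are independent of $n$ and $m$. The example shows why the bookmaker needs to move the state.

\begin{example}
The bet with an appraiser who gives probability $p$ to heads pays $(p-\mathbf 1_{\text{heads}})\ln\frac{p}{1-p}$. If all coins show heads, the bookmaker loses every bet. However, once a coin has been redrawn by a random appraiser, it shows heads with probability $33/40$. A bet on that coin then yields on average
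\[
\frac12\left(\frac3{40}\ln9-\frac3{40}\ln3\right)=\frac{3}{80}\ln3\approx0.041 .
\]
When $N/n$ is large, most bets concern coins that have been redrawn, so we obtain a Dutch book.\hfill$\triangle$
\end{example}

The proof uses two lemmas. The first concerns one round.

\begin{lemma}\label{Lem:step}
For every agent $i$ and distribution $\pi$,
\[
e_i(\pi)\leq\E_\pi g_i+h(\pi T_i)-h(\pi)\qquad\text{and}\qquad\TV(\pi,\pi T_i)\leq\sqrt{e_i(\pi)}.
\]
\end{lemma}

\textbf{Proof.} The kernel $T_i$ replaces each $\pi_A$ with $p_A$ and changes nothing else. Hence,
\[
h(\pi T_i)-h(\pi)=\sum_A\pi(A)\left(h(p_A)-h(\pi_A)\right).
\]
Adding $\E_\pi g_i$, we obtain $\pi(O_i)+\sum_A\pi(A)\KL(\pi_A\|p_A)$. By Jensen's inequality, $\KL(\pi_A\|p_A)\geq-2\ln c_A\geq1-c_A^2$, which gives the first claim. For the second, the standard bound $\TV(\pi_A,p_A)\leq\sqrt{1-c_A^2}$ and the Cauchy--Schwarz inequality give
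\[
\TV(\pi,\pi T_i)=\sum_A\pi(A)\TV(\pi_A,p_A)\leq\sqrt{e_i(\pi)}.\tag*{$\blacksquare$}
\]

The second lemma bounds the influence of earlier rounds. Fix $s\geq0$ and draw $i_0,i_1,\dots,i_s$ independently from $w$. Here $i_0$ is the agent who bets, and $i_r$ is the agent who moved the state $r$ rounds earlier. Build a list, the \emph{cone}, as follows. Start with $i_0$. For $r=1,\dots,s$, append $i_r$ if its support meets the support of some member of the list.

If a function depends only on a set of sites $R$, then $T_j$ leaves it unchanged when $S_j\cap R=\emptyset$, and in any case turns it into a function of $R\cup S_j$. So, if the cone is $(i_0,j_1,\dots,j_\ell)$,
\begin{equation}
T_{i_s}\cdots T_{i_1}g_{i_0}=T_{j_\ell}\cdots T_{j_1}g_{i_0}. \label{Eq:cone}
\end{equation}
The expectation of the left-hand side is $\sum_iw_iT^sg_i$.

\begin{lemma}\label{Lem:cone}
For every nonnegative function $\phi$ on the agents, the expected sum of $\phi$ over the cone, counting repetitions, is at most $(1+k\Delta)^s\sum_iw_i\phi(i)$.
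\end{lemma}

\textbf{Proof.} If position $r$ enters the cone, there are positions $0=r_0<r_1<\dots<r_t=r$ such that the supports of consecutive agents $i_{r_{a-1}}$ and $i_{r_a}$ meet. Fix such positions and condition on $i_{r_t}$. A random support meets a given one with probability at most $k\Delta$. Drawing $i_{r_{t-1}},\dots,i_{r_0}$ in this order, all $t$ meetings occur with probability at most $(k\Delta)^t$. Summing over the $\binom st$ choices of positions and over $t$, the expected sum is at most $\sum_t\binom st(k\Delta)^t\sum_iw_i\phi(i)$.\hfill$\blacksquare$

\bigskip

\textbf{Proof of Theorem \ref{Thm:DB}.}

\textbf{1)} Let $\mu_s=\delta_xT^s$. By Lemma \ref{Lem:step} and the concavity of entropy,
\[
\lambda\leq e(\mu_s)\leq\sum_iw_i\E_{\mu_s}g_i+h(\mu_{s+1})-h(\mu_s).
\]
Average over $s<N$, and use $h(\mu_0)=0$ and $h(\mu_N)\leq n\ln q$.

\textbf{2)} Write $e_i=e_i(\pi)\in[0,1]$. Since $\E_{\pi T_i}g_i=\pi(O_i)\leq e_i$, Lemma \ref{Lem:step} gives
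\[
\E_\pi g_i\leq e_i+2B\sqrt{e_i}\leq3B\sqrt{e_i}.
\]
Markov kernels do not increase total variation distance, so by the triangle inequality
\[
\TV(\pi T_{j_\ell}\cdots T_{j_1},\pi)\leq\sum_{a=1}^{\ell}\sqrt{e_{j_a}}.
\]
Thus, the expectation of (\ref{Eq:cone}) under $\pi$ is at most $3B$ times the sum of $\sqrt{e_j}$ over the cone. Now apply Lemma \ref{Lem:cone}, together with $(1+k\Delta)^s\leq\exp(k\Delta N)$ and $\sum_iw_i\sqrt{e_i}\leq\sqrt{e(\pi)}$.

For the last statement, if $\lambda>0$, part 1 yields a Dutch book for large $N$. If $\lambda=0$, part 2 rules one out for every $N$.\hfill$\blacksquare$

\subsection{Computing the profit}

Although the bookmaker randomizes, her expected profit can be estimated without randomness. For $\theta$ the reciprocal of an integer at least $3$, call a belief rule \emph{$\theta$-rounded} if all its probabilities are multiples of $\theta$. For such rules we can take $B=\ln(1/\theta)$.

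\begin{proposition}\label{Pro:compute}
Fix $k,q,D,\theta$ and $\alpha>0$. Given a $D$-balanced belief system with rational weights and $\theta$-rounded rules, and a state $x$, one can compute $G_N(x)$ for $N=n\lceil(\ln q)/\alpha\rceil$ within $\alpha$ in deterministic polynomial time.
\end{proposition}

\textbf{Proof.} Let
\begin{equation}
\Gamma=\exp\left(kD\lceil(\ln q)/\alpha\rceil\right)\geq\exp(k\Delta N), \label{Eq:Gamma}
\end{equation}
and let $M=\lceil2B\Gamma/\alpha\rceil$. Both are constants. By Lemma \ref{Lem:cone} with $\phi=1$, for each $s<N$ the cone has more than $M$ members with probability at most $\Gamma/M$. Since (\ref{Eq:cone}) is bounded by $B$, ignoring these cones causes an error of at most $\alpha/2$.

There are at most $(m+1)^M$ lists with at most $M$ members. As $s$ grows, the cone is a Markov chain on lists, whose transition probabilities are sums of weights. So, the probabilities of all short lists, for all $s<N$, are found exactly by $N$ multiplications of a vector by a rational matrix of polynomial size. For each short list, the right-hand side of (\ref{Eq:cone}) involves at most $kM$ sites, and its value at $x$ is found within $\alpha/2$ by enumeration.\hfill$\blacksquare$

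\section{The certification theorem}

We now drop balancedness and allow for arbitrary stoquastic terms. An input lists the supports, the rational weights and the terms. The entries of the terms are rationals or signed square roots of rationals, so belief systems with rational probabilities are included.

\begin{theorem}\label{Thm:NP}
For all $k$, $q$ and $\varepsilon>0$, there exist $\eta>0$ and a deterministic polynomial-time verifier such that, for every stoquastic $k$-local Hamiltonian $H$:
\begin{enumerate}
\item if $\lambda(H)\geq\varepsilon$, the verifier rejects every certificate;
\item if $\lambda(H)\leq\eta$, the verifier accepts some certificate of polynomial length.
\end{enumerate}
\end{theorem}

The obstacle is a site of high degree. It can be redrawn many times before a site of low degree is visited once, and then the cones are no longer bounded. We handle it with two lemmas, which are proved in the Appendix.

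A \emph{band partition} groups the sites according to which interval, in a partition of the real line into intervals, contains $\log_2d_v$. Term $i$ is \emph{$F$-separated} if any two sites of $S_i$ in different bands have degrees that differ by a factor of at least $F$. The first lemma says that, for such terms, the bands may be taken to be independent, however many they are.

\begin{lemma}\label{Lem:bands}
For every $\gamma>0$ there is $F\geq2$, depending only on $k,q,\gamma$, with the following property. For every $H$ and every band partition, there is a distribution $\pi=\bigotimes_b\pi_b$, independent across the bands $b$, such that
\[
\sum_{i\ F\text{-separated}}w_i\langle\sqrt\pi,H_i\sqrt\pi\rangle\leq\lambda(H)+\gamma .
\]
\end{lemma}

The second lemma replaces a nearly satisfied term with one belief rule for each band. A \emph{density matrix} is a positive semidefinite matrix of trace one.

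\begin{lemma}\label{Lem:split}
For every $\zeta>0$ there is $\tau>0$, depending only on $k,q,\zeta$, with the following property. Let $0\preceq L\preceq\Id$ be a stoquastic matrix on at most $k$ sites, divided into groups $1,\dots,\ell$. Let $\rho_a$ be a density matrix with nonnegative entries on group $a$, and suppose that $\tr\left(L\bigotimes_a\rho_a\right)\leq\tau$. Then there are belief rules on the groups, with projectors $\Pi_a$, such that
\[
\tr\left(\rho_a(\Id-\Pi_a)\right)\leq\zeta\ \text{ for all }a,\qquad L\preceq\zeta\Id+\sum_a(\Id-\Pi_a).
\]
\end{lemma}

We also need to round beliefs. Any $p_C$ can be replaced by a distribution $p'_C$ whose values are multiples of $\theta$ and differ from those of $p_C$ by at most $\theta$. Elements that receive probability zero become ruled out. Then $\|\sqrt{p_C}-\sqrt{p'_C}\|_2^2\leq\|p_C-p'_C\|_1\leq q^k\theta$. Since cells are disjoint, the projector of the rounded rule satisfies, in operator norm,
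\begin{equation}
\|\Pi-\Pi'\|\leq\sqrt{q^k\theta}. \label{Eq:round}
\end{equation}

\bigskip

\textbf{Proof of Theorem \ref{Thm:NP}.}

\textbf{Constants.} Fix a rational $\alpha$ with $0<\alpha\leq\varepsilon/(11k)$, and let $J=\lceil k^2/\alpha\rceil$ and $t_0=1$. For $j=0,\dots,J-1$, given $t_j$, define the following in order.
\begin{itemize}
\item Let $D_j=\lceil k\,2^{t_jk^2/\alpha}\rceil$, and let $\Gamma_j$ be given by (\ref{Eq:Gamma}) with $D=D_j$.
\item Choose $\theta_j$ so small that $\zeta_j=\sqrt{q^k\theta_j}$ satisfies
\begin{equation}
(k+1)\zeta_j\leq\alpha\qquad\text{and}\qquad3\ln(1/\theta_j)\,\Gamma_j\sqrt{2\zeta_j}\leq\alpha. \label{Eq:theta}
\end{equation}
This is possible because $\theta^{1/4}\ln(1/\theta)\to0$.
\item Take $\tau_j$ from Lemma \ref{Lem:split} for $\zeta_j$, and $F_j$ from Lemma \ref{Lem:bands} for $\gamma=\alpha\tau_j/2$.
\item Let $t_{j+1}=\max\{t_j+1,\log_2F_j\}$.
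\end{itemize}
Finally, let $\eta=\min_j\alpha\tau_j/2$. All these numbers depend only on $k,q,\varepsilon$.

\bigskip

\textbf{The verifier.} A certificate consists of an index $j<J$; a partition of the sites into sets $b$; a $\theta_j$-rounded belief rule on each nonempty $S_i\cap b$, with projector $\Pi_{i,b}$; and a state $x$.

For each $b$, let $W_b$ be the total weight of the terms whose support meets $b$. Note that $\sum_bW_b\leq k$. These terms, with weights $w_i/W_b$ and the rules in the certificate, form a belief system on the sites of $b$. Let $\lambda_b$ be its incoherence, and $G^b$ its profit function for $N=|b|\lceil(\ln q)/\alpha\rceil$. Let $u_i$ be the largest eigenvalue of $H_i-\sum_b(\Id-\Pi_{i,b})$, where the sum is over the sets $b$ that meet $S_i$. Define
\[
U=\sum_iw_iu_i+\sum_bW_b\left(G^b(x_b)+\alpha\right).
\]

The verifier rejects unless each of these belief systems is $D_j$-balanced. It then computes each $u_i$ within $\alpha$, which involves a matrix of size at most $q^k$, and each $G^b(x_b)$ within $\alpha$, by Proposition \ref{Pro:compute}. This gives an estimate of $U$ with error at most $2k\alpha$. It accepts if the estimate is at most $8k\alpha$.

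\bigskip

\textbf{1)} Suppose that a certificate is accepted, so that $U\leq10k\alpha<\varepsilon$. By the definition of $u_i$,
\[
H\preceq\Big(\sum_iw_iu_i\Big)\Id+\sum_b\ \sum_{i:S_i\cap b\neq\emptyset}w_i(\Id-\Pi_{i,b}).
\]
The summand for $b$ acts only on the sites of $b$ and has least eigenvalue $W_b\lambda_b$. Evaluating at the tensor product of the minimizing vectors gives
\[
\lambda(H)\leq\sum_iw_iu_i+\sum_bW_b\lambda_b.
\]
By part 1 of Theorem \ref{Thm:DB}, $\lambda_b\leq G^b(x_b)+\alpha$. Hence, $\lambda(H)\leq U<\varepsilon$.

\bigskip

\textbf{2)} Suppose that $\lambda(H)\leq\eta$. We build a certificate, setting aside three sets of terms along the way.

Call $|\log_2d_v-\log_2d_{v'}|$ the \emph{gap} between sites $v$ and $v'$. Each support contains at most $k^2$ pairs of sites, and the $J$ intervals $(t_j,t_{j+1}]$ are disjoint. So, for some $j$, the terms with a gap in $(t_j,t_{j+1}]$ have total weight at most $\alpha$. Fix this $j$ and set these terms aside.

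Cut the real line into intervals of length $t_jk^2/\alpha$, with a uniformly random shift. Two sites with gap at most $t_j$ fall into different bands with probability at most $\alpha/k^2$. So, for some shift, the terms that contain such a split pair have total weight at most $\alpha$. Fix this band partition and set these terms aside too. In each remaining term, sites in different bands have gap above $t_{j+1}$, so the term is $F_j$-separated.

Within a band $b$, degrees differ by a factor of at most $2^{t_jk^2/\alpha}$, and $kW_b\geq\sum_{v\in b}d_v$. Therefore, $|b|\max_{v\in b}d_v/W_b\leq D_j$, and the balancedness check is passed.

Take $\pi=\bigotimes_b\pi_b$ from Lemma \ref{Lem:bands}. The remaining terms have total weighted energy at most $\eta+\alpha\tau_j/2\leq\alpha\tau_j$ at $\sqrt\pi$. By Markov's inequality, those with $\langle\sqrt\pi,H_i\sqrt\pi\rangle>\tau_j$ have total weight at most $\alpha$. Set them aside as well.

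To each term that was set aside, assign the trivial rules in which every element is a cell. Then $\Pi_{i,b}=\Id$ and $u_i\leq1$. For any other term, let $\rho_{i,b}$ be the partial trace of $\sqrt{\pi_b}\sqrt{\pi_b}^{\,T}$ over $b\setminus S_i$. It has nonnegative entries, and
\[
\tr\Big(H_i\bigotimes_b\rho_{i,b}\Big)=\langle\sqrt\pi,H_i\sqrt\pi\rangle\leq\tau_j.
\]
Apply Lemma \ref{Lem:split} and round the resulting rules. By (\ref{Eq:round}) and (\ref{Eq:theta}),
\[
\tr\left(\rho_{i,b}(\Id-\Pi_{i,b})\right)\leq2\zeta_j\qquad\text{and}\qquad u_i\leq(k+1)\zeta_j\leq\alpha .
\]
Thus, $\sum_iw_iu_i\leq4\alpha$, and every agent in the system of band $b$ has incoherence at most $2\zeta_j$ with $\pi_b$. By part 2 of Theorem \ref{Thm:DB} and (\ref{Eq:theta}), $\E_{\pi_b}G^b\leq\alpha$. Choose $x_b$ with $G^b(x_b)\leq\alpha$ for each $b$. Then $U\leq4\alpha+2k\alpha\leq6k\alpha$, and the verifier accepts.\hfill$\blacksquare$

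\section{Applications}

\paragraph{Common priors}

Applying Theorem \ref{Thm:NP} to the terms $\Id-\Pi_i$ determines the complexity of the question we started from.

\begin{corollary}
For all $k$, $q$ and $\varepsilon>0$, there is $\eta>0$ such that distinguishing belief systems with incoherence at most $\eta$ from those with incoherence at least $\varepsilon$ is in NP. For $k=3$, $q=2$ and sufficiently small $\varepsilon$, the problem is NP-hard, even when the positive instances have a common prior.
\end{corollary}

\textbf{Proof.} Only hardness remains. Given a 3-CNF formula, create one agent per clause, with equal weights. He rules out the assignment that falsifies his clause, and each other assignment of its variables is a cell. Then $e(\pi)$ is the expected fraction of violated clauses. By the PCP theorem (Arora and Safra 1998, Arora et al.\ 1998), for some $\varepsilon>0$ it is NP-hard to distinguish satisfiable formulas from those in which every assignment violates at least a fraction $\varepsilon$ of the clauses.\hfill$\blacksquare$

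\paragraph{The stoquastic PCP conjecture}

Here NP and MA are classes of promise problems, and hardness refers to deterministic polynomial-time many-one reductions. Aharonov and Grilo (2019) obtained the equivalence of the first and last statements below for uniform Hamiltonians of bounded degree.

\begin{corollary}
For stoquastic local Hamiltonians, the following are equivalent:
\begin{enumerate}
\item for some $k,q$ and $\varepsilon>0$, it is MA-hard to distinguish $\lambda(H)=0$ from $\lambda(H)\geq\varepsilon$;
\item for some $k,q$ and $\varepsilon>0$, and every $\eta\in(0,\varepsilon)$, it is MA-hard to distinguish $\lambda(H)\leq\eta$ from $\lambda(H)\geq\varepsilon$;
\item MA${}={}$NP.
\end{enumerate}
\end{corollary}

\textbf{Proof.} $\mathbf{1\Rightarrow2)}$ The same reduction works for every $\eta$.

$\mathbf{2\Rightarrow3)}$ For the $\eta$ of Theorem \ref{Thm:NP}, the problem is MA-hard and belongs to NP.

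$\mathbf{3\Rightarrow1)}$ The problem is NP-hard by the previous corollary, hence MA-hard.\hfill$\blacksquare$

\bigskip

So, a gap amplification for frustration-free stoquastic Hamiltonians would derandomize MA even if it destroyed uniformity, created sites of unbounded degree, and introduced a sufficiently small constant frustration. It only needs to preserve stoquasticity and to keep the locality and the alphabet bounded.

\section{Conclusion}

Agents whose local beliefs are far from a common prior lose money in expectation on a simple sequence of fair bets, from every initial state. After separating the sites by degree, the expected loss can be estimated deterministically, and one state at which it is small serves as a proof of approximate coherence. This places the constant-gap problem for all nearly frustration-free stoquastic Hamiltonians in NP. The argument uses that a nearly satisfied term almost determines the local conditionals of the ground state. When the frustration is large, those conditionals may depend on the whole state, and we do not know whether a short certificate exists.

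\appendix

\section{Appendix}

\textbf{Proof of Lemma \ref{Lem:bands}.} We measure a few random sites, show that this nearly decouples distant bands, and then return to a probability distribution.

\emph{Measurement.} Fix positive semidefinite $q\times q$ matrices $M_1,\dots,M_r$ that sum to $\Id$ and span the Hermitian matrices. Their tensor products span the Hermitian matrices on several sites. So, by the equivalence of norms, there is $K=K(k,q)$ such that every Hermitian $X$ on at most $k$ sites has trace norm
\begin{equation}
\|X\|_1\leq K\sum_z\Big|\tr\Big(X\bigotimes_vM_{z_v}\Big)\Big|. \label{Eq:IC}
\end{equation}
Let $\psi$ be a unit vector with energy $\lambda(H)$. Let $Z=(Z_v)_v$ be the random vector with $\Pr(Z=z)=\langle\psi,\bigotimes_vM_{z_v}\psi\rangle$.

Fix $p_0\in(0,1/2)$. Draw $p$ uniformly from $[p_0,2p_0]$, and let $R$ contain each site independently with probability $p$. Given $R$ and $Z_R=z$, consider on the sites outside $R$ the density matrix
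\[
\frac{1}{\Pr(Z_R=z)}\tr_R\Big(\Big(\bigotimes_{v\in R}M_{z_v}\Big)\psi\psi^*\Big).
\]
Measuring it gives the conditional law of the other coordinates of $Z$, and its average over $z$ is $\tr_R(\psi\psi^*)$. Let $\rho$ be its tensor product with any fixed density matrix on $R$. Write $\rho_S$ for the marginal of $\rho$ on a set of sites $S$, and let $\sigma=\bigotimes_b\rho_b$.

Take an $F$-separated term $i$, and let $Q_1,\dots,Q_\ell$ be the nonempty intersections of $S_i$ with the bands, in increasing order of degree. For a given $R$, let
\[
C_i(R)=\sum_aI\left(Z_{Q_a};Z_{Q_{a+1}\cup\dots\cup Q_\ell}\,\middle|\,Z_R\right).
\]
This is the average over $z$ of the relative entropy between the conditional law of $Z_{S_i}$ and the product of its marginals on the groups. Suppose that $S_i\cap R=\emptyset$. Since $\sigma_{S_i}=\bigotimes_a\rho_{Q_a}$, inequality (\ref{Eq:IC}) and Pinsker's inequality bound the average of $\|\rho_{S_i}-\sigma_{S_i}\|_1$ by $K\sqrt{2C_i(R)}$. The event $S_i\cap R\neq\emptyset$ has probability at most $2kp_0$. Using $0\preceq H_i\preceq\Id$ and Jensen's inequality, we obtain
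\begin{equation}
\E\sum_iw_i\tr(H_i\sigma)\leq\lambda(H)+2kp_0+K\sqrt{2\sum_iw_i\,\E C_i(R)}, \label{Eq:energy}
\end{equation}
where, here and below, $i$ ranges over the $F$-separated terms.

\emph{Information bound.} For each integer $t$, let $V_t=\{v:d_v\geq F2^t\}$. For each site $v$, let $t(v)=\lfloor\log_2d_v\rfloor$ and
\[
Y_v(R)=I\left(Z_v;Z_{V_{t(v)}}\,\middle|\,Z_R\right)\geq0.
\]
If $v\in Q_a$, then $Q_{a+1}\cup\dots\cup Q_\ell\subseteq V_{t(v)}$, by separation. Order each group, and let $P_v$ be the set of predecessors of $v$ in its group. The chain rule gives
\[
C_i(R)\leq\sum_{v\in S_i}Y_v(R\cup P_v).
\]
Given $p$, the law of $R\cup P_v$ is the law of $R$ conditional on $P_v\subseteq R$, an event of probability at least $p_0^k$. Therefore,
\begin{equation}
\sum_iw_i\,\E C_i(R)\leq p_0^{-k}\sum_vd_v\,\E Y_v(R). \label{Eq:chain}
\end{equation}

Now fix $t$, and let $f(p)=\E[h(Z_{V_t}|Z_R)\,|\,p]$. This polynomial takes values in $[0,|V_t|\ln r]$ for $p\in[0,1]$. Differentiating with respect to the inclusion probability of each site,
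\[
-f'(p)=\sum_v\E\left[I(Z_v;Z_{V_t}|Z_{R\setminus\{v\}})\,\middle|\,p\right]\geq\sum_v\E\left[I(Z_v;Z_{V_t}|Z_R)\,\middle|\,p\right],
\]
because the last mutual information vanishes when $v\in R$. Averaging over $p$,
\[
\sum_{v:t(v)=t}\E Y_v(R)\leq\frac{|V_t|\ln r}{p_0}.
\]
Since $d_v<2^{t(v)+1}$,
\[
\sum_vd_v\,\E Y_v(R)\leq\frac{\ln r}{p_0}\sum_t2^{t+1}|V_t|=\frac{\ln r}{p_0}\sum_v\ \sum_{t:2^t\leq d_v/F}2^{t+1}\leq\frac{4k\ln r}{p_0F}.
\]
By (\ref{Eq:chain}), the right-hand side of (\ref{Eq:energy}) is at most
\[
\lambda(H)+2kp_0+K\sqrt{\frac{8k\ln r}{p_0^{k+1}F}}.
\]
Choosing $p_0$ small and then $F$ large makes this at most $\lambda(H)+\gamma$. Fix a realization of $\sigma$ with $\sum_iw_i\tr(H_i\sigma)\leq\lambda(H)+\gamma$.

\emph{Back to a distribution.} Let $\pi$ be the diagonal of $\sigma$. It is independent across bands. Since $\sigma$ is positive semidefinite, $|\sigma(x,y)|\leq\sqrt{\pi(x)\pi(y)}$. The off-diagonal entries of $H_i$ are nonpositive, so $\langle\sqrt\pi,H_i\sqrt\pi\rangle\leq\tr(H_i\sigma)$ for every term.\hfill$\blacksquare$

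\bigskip

\textbf{Proof of Lemma \ref{Lem:split}.} Suppose first that $\tr(L\bigotimes_a\rho_a)=0$. Let $L_1$ be the partial trace of $L(\Id\otimes\rho_2\otimes\dots\otimes\rho_\ell)$ over groups $2,\dots,\ell$. It is positive semidefinite. It is also stoquastic, because each off-diagonal entry is a nonnegative combination of off-diagonal entries of $L$. By Lemma \ref{Lem:kernel}, the projector $\Pi_1$ onto its kernel is the projector of a belief rule. From $\tr(L_1\rho_1)=0$ we get $\tr(\rho_1(\Id-\Pi_1))=0$. Moreover,
\[
\tr\left(L(\Pi_1\otimes\rho_2\otimes\dots\otimes\rho_\ell)\right)=\tr(L_1\Pi_1)=0.
\]
The matrix $\Pi_1$ is positive semidefinite with nonnegative entries. So, we can put it in place of $\rho_1$ and repeat the argument for group $2$, and so on. We end with projectors such that $\tr(\rho_a(\Id-\Pi_a))=0$ for all $a$ and $\tr(L\Pi)=0$, where $\Pi=\bigotimes_a\Pi_a$. Then $L\Pi=0$, and
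\[
L=(\Id-\Pi)L(\Id-\Pi)\preceq\Id-\Pi\preceq\sum_a(\Id-\Pi_a),
\]
where the last inequality holds because the projectors commute.

Now suppose that the lemma fails for some $\zeta>0$. Then there is a sequence of counterexamples along which $\tr(L\bigotimes_a\rho_a)\to0$. Along a subsequence, the sizes of the groups are constant and all the matrices converge. The limit satisfies the hypotheses with trace zero, so it admits projectors that satisfy the conclusions with $0$ in place of $\zeta$. By continuity, the same projectors satisfy the conclusions with $\zeta$ far enough along the subsequence, a contradiction.\hfill$\blacksquare$

\section*{References}

\begin{description}
\item Aharonov, D., and A. B. Grilo (2019). Stoquastic PCP vs.\ randomness. \emph{Proceedings of FOCS}.
\item Arora, S., C. Lund, R. Motwani, M. Sudan, and M. Szegedy (1998). Proof verification and the hardness of approximation problems. \emph{Journal of the ACM} 45.
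\item Arora, S., and S. Safra (1998). Probabilistic checking of proofs: a new characterization of NP. \emph{Journal of the ACM} 45.
\item Barak, B., P. Raghavendra, and D. Steurer (2011). Rounding semidefinite programming hierarchies via global correlation. \emph{Proceedings of FOCS}.
\item Brand\~{a}o, F. G. S. L., and A. W. Harrow (2016). Product-state approximations to quantum states. \emph{Communications in Mathematical Physics} 342.
\item Bravyi, S., A. J. Bessen, and B. M. Terhal (2006). Merlin-Arthur games and stoquastic complexity. arXiv:quant-ph/0611021.
\item Bravyi, S., and B. M. Terhal (2009). Complexity of stoquastic frustration-free Hamiltonians. \emph{SIAM Journal on Computing} 39.
\item Emerson, G. (2026). On the complexity of the compatibility problem for succinctly encoded conditional distributions. arXiv:2608.31120.
\item Lebowitz, J. L., and H. Spohn (1999). A Gallavotti--Cohen-type symmetry in the large deviation functional for stochastic dynamics. \emph{Journal of Statistical Physics} 95.
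\item Morris, S. (1994). Trade with heterogeneous prior beliefs and asymmetric information. \emph{Econometrica} 62.
\item Nguyen, H. N., and K. Onak (2008). Constant-time approximation algorithms via local improvements. \emph{Proceedings of FOCS}.
\item Raghavendra, P., and N. Tan (2012). Approximating CSPs with global cardinality constraints using SDP hierarchies. \emph{Proceedings of SODA}.
\item Rodrigues-Neto, J. A. (2009). From posteriors to priors via cycles. \emph{Journal of Economic Theory} 144.
\item Samet, D. (1998). Common priors and separation of convex sets. \emph{Games and Economic Behavior} 24.
\item Schnakenberg, J. (1976). Network theory of microscopic and mac\-ro\-scop\-ic behavior of master equation systems. \emph{Reviews of Modern Physics} 48.
\end{description}

\end{document}
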